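\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\calG}{\mathcal G}
\newcommand{\calF}{\mathcal F}
\newcommand{\calS}{\mathcal S}
\newcommand{\calN}{\mathcal N}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\allowdisplaybreaks

\title[The exceptional lattices of Hermite functions]{Differential Equations on the Torus and the Exceptional Lattices of Hermite Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every Hermite function $h_n$ and every density $D>1$, all but finitely many lattices of density $D$, up to rotation, generate a Gabor frame, unless $n$ is odd and $D=\frac{m+1}{m}$. For $n=1$ there are no exceptional lattices, whether $D$ is rational or not. For $n=3$ we characterize all exceptional lattices by explicit determinants, and for $n=2$ all rectangular ones. This gives the complete frame sets of $h_2$ and $h_3$. The proofs rest on an exact criterion for the frame property in terms of a differential equation of order $n$ with elliptic coefficients, which for $n=2$ is Lam\'e's equation.
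\end{abstract}

\maketitle

\section{Introduction and results}

We study the question of which lattices turn the time-frequency shifts of a Hermite function into a frame. For $g\in L^2(\R)$ and a lattice $\Lambda\subset\R^2$, the \emph{Gabor system}
$$
\calG(g,\Lambda)=\{e^{2\pi i\omega t}g(t-x):(x,\omega)\in\Lambda\}
$$
is a \emph{frame} if $\sum_{\varphi\in\calG(g,\Lambda)}|\langle f,\varphi\rangle|^2$ is comparable to $\|f\|^2$, uniformly in $f\in L^2(\R)$. The \emph{density} $D(\Lambda)$ is the reciprocal of the covolume of $\Lambda$. Our windows are the Hermite functions
$$
h_n(t)=e^{\pi t^2}\frac{d^n}{dt^n}e^{-2\pi t^2}.
$$
For them, the frame property is unchanged when $\Lambda$ is rotated, and it requires $D(\Lambda)>1$ by the density and Balian--Low theorems \cite{Heil}. For $n=0$ this condition is sufficient \cite{Lyu,SW}. For odd $n$, Lyubarskii and Nes \cite{LN} found that the densities $\frac{m+1}m$, $m\in\N$, must be excluded.

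Liehr, Shafkulovska and Taylor \cite{LST} proved that $h_1$ has no other obstruction among lattices of rational density. For $n\ge2$ further obstructions do exist \cite{Lem17,HLV}. Our main result treats all orders and all lattices, and shows that these further obstructions are sporadic.

\begin{theorem}\label{thm:main}
Let $n\in\N$ and $D>1$. If $D$ is rational, write $D=\frac qp$ with $p,q\in\N$ coprime.
\begin{enumerate}
\item If $D$ is irrational or $q\ge p+n+1$, then $\calG(h_n,\Lambda)$ is a frame for every lattice $\Lambda$ of density $D$.
\item If $n$ is odd and $q=p+1$, then $\calG(h_n,\Lambda)$ is a frame for no lattice $\Lambda$ of density $D$.
\item In all remaining cases, $\calG(h_n,\Lambda)$ is a frame for all but finitely many lattices $\Lambda$ of density $D$, counted up to rotation.
\end{enumerate}
\end{theorem}

Part (2) is known \cite{LN,Fau}, and so is part (1) for rectangular lattices \cite{FP,Lem26}. The main assertion is part (3). For $n=1$ this case is empty, so for an arbitrary lattice
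$$
\calG(h_1,\Lambda)\text{ is a frame}\iff D(\Lambda)>1\text{ and }D(\Lambda)\notin\{\tfrac{m+1}m:m\in\N\}.
$$

For $n=2,3$ we can locate the exceptions in (3). Throughout the paper we put
$$
\ell=\frac1{D-1},\qquad \kappa=\ell(\ell+1),
$$
so that $\ell=p/(q-p)$ in lowest terms if $D=q/p$. We identify $(x,\omega)$ with $x-i\omega\in\C$. Let $e_1,e_2,e_3$ be the values of the Weierstrass function $\wp$ of $\Lambda$ at the half-periods. If $\Lambda=\mu(\Z+\tau\Z)$ with $\Im\tau>0$, and $E_2$ is the normalized Eisenstein series of weight two, we set
\begin{equation}\label{eq:e0}
e_0=\frac1{\mu^2}\Big(\frac{\pi^2}3E_2(\tau)-\frac\pi{\Im\tau}\Big),\qquad v_i=e_i+e_0,\qquad \rho_i=\prod_{j\in\{1,2,3\}\setminus\{i\}}(e_i-e_j).
\end{equation}
For $2\ell\in\N$, let $J_1,J_2,J_3$ be the spin-$\ell$ matrices. These are the Hermitian matrices that act on an orthonormal basis $f_{-\ell},f_{-\ell+1},\dots,f_\ell$ by $J_3f_k=kf_k$ and $(J_1+iJ_2)f_k=\sqrt{(\ell-k)(\ell+k+1)}\,f_{k+1}$.

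\begin{theorem}\label{thm:h2}
Let $D(\Lambda)=\frac qp$ in lowest terms. Suppose that $q=p+2$, or that $q=p+1$ and $\Lambda$ is rectangular. Then $\calG(h_2,\Lambda)$ is a frame if and only if
$$
\det\big(v_1J_1^2+v_2J_2^2+v_3J_3^2\big)\neq0.
$$
The hyperbola $ab=\frac pq$ contains at least $2p-1$ points (if $q=p+1$), or at least $\frac{p+1}2$ points (if $q=p+2$), for which $\calG(h_2,a\Z\times b\Z)$ is not a frame.
\end{theorem}

\begin{theorem}\label{thm:h3}
Let $D(\Lambda)=\frac qp$ in lowest terms, with $q-p\in\{2,3\}$. For $i=1,2,3$, let $M_i$ be the tridiagonal matrix indexed by $s=-\ell,-\ell+1,\dots,-\ell+\lfloor p/2\rfloor$ whose entries in the positions $(s+1,s)$, $(s,s)$ and $(s-1,s)$ are, respectively,
\begin{gather*}
a(s)=(2s-\ell)(2s-\ell+1)(s+\ell+1),\\
b(s)=3s(4e_is^2-\kappa v_i),\qquad c(s)=2\rho_is(s-1)(2s-1).
\end{gather*}
Then $\calG(h_3,\Lambda)$ is a frame if and only if $M_1,M_2,M_3$ are invertible.
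\end{theorem}

Together with Theorem \ref{thm:main}, these results decide the frame property of $h_2$ on every rectangular lattice and that of $h_3$ on every lattice. For example, $h_2$ fails at density $3$, and $h_3$ fails at density $4$, exactly when $e_0=0$. This holds for the square lattice, in agreement with \cite{Lem17}.

\subsection{Relation to previous and recent work}
The \emph{frame set} of $h_n$ is the set of $(a,b)$ for which $\calG(h_n,a\Z\times b\Z)$ is a frame. Gr\"ochenig \cite{Gro14} conjectured that it is the region $ab<1$, with the hyperbolas $ab=\frac m{m+1}$ removed when $n$ is odd. Lemvig \cite{Lem17} and Horst, Lemvig and Videb\ae k \cite{HLV} disproved this for every $n\geq 2$, with counterexamples on the hyperbolas $ab=\frac12,\frac13,\frac14,\frac23$. By Theorem \ref{thm:main}, the conjecture is correct outside a discrete subset of $\{ab<1\}$. By Theorem \ref{thm:h2}, this subset is infinite for $n=2$.

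On the positive side, Gr\"ochenig and Lyubarskii \cite{GL} proved that $D(\Lambda)>n+1$ is sufficient. The condition $q\ge np+2$ was obtained in \cite{LST}, and frame regions for large $n$ in \cite{FSZ}. Faulhuber and Petersen \cite{FP} determined the frame set of $h_1$ by counting zeros of Wronskians. The closest work to ours is that of Lemvig \cite{Lem26}. He extended their method and proved Theorem \ref{thm:main}(1) for rectangular lattices and all polynomial multiples of a Gaussian. His theorems leave open what happens when $q\le p+n$, which is our main subject.

Our method is different, although it shares with \cite{FP,Lem26} the use of the commutation relation between lattice translations. We combine an injectivity criterion of Gr\"ochenig \cite{Gro07} with the modified sigma function, which also appears in \cite{GL}. The change of variables in Section \ref{sec:ode} is the usual separation of the centre of mass, and the resulting operators are weighted Hirota derivatives. For $n=2$ we use Halphen's substitution in Lam\'e's equation \cite[Chap.~XXIII]{WW}. The link between that equation and the quantum top $\sum v_iJ_i^2$ is due to Kramers and Ittmann; see \cite{GV}.

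\section{Preliminaries}

\subsection{Gabor frames and Fock spaces}
For $s>0$, let $\calF_s^\infty$ be the space of entire functions $F$ such that $|F(z)|e^{-\pi s|z|^2/2}$ is bounded. The operators
$$
W_a^sF(z)=e^{\pi s(\bar az-|a|^2/2)}F(z-a),\qquad a\in\C,
$$
translate this weighted modulus, and they satisfy
\begin{equation}\label{eq:weyl}
W^s_aW^s_b=e^{\pi is\Im(\bar ab)}W^s_{a+b}.
\end{equation}
The Bargmann transform $\mathcal B$ sends $h_n$ to a multiple of $z^n$ and the modulation space $M^\infty$ onto $\calF_1^\infty$. It turns time-frequency shifts into unimodular multiples of the operators $W_a^1$ \cite{Gro01}. Hence, for $g\in\operatorname{span}\{h_0,\dots,h_n\}$, we have $\langle F,\mathcal Bg\rangle=P_g(\partial)F(0)$ with a polynomial $P_g$ of degree at most $n$. Every such polynomial occurs, and $P_{h_n}$ is a multiple of $X^n$.

By \cite[Thm.~3.1]{Gro07}, a lattice Gabor system with window in the Feichtinger algebra is a frame if and only if no nonzero element of $M^\infty$ annihilates it. In our setting this reads as follows.

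\begin{theorem}\label{thm:gro}
Let $0\ne g\in\operatorname{span}\{h_0,\dots,h_n\}$. Then $\calG(g,\Lambda)$ fails to be a frame if and only if some nonzero $F\in\calF_1^\infty$ satisfies $P_g(\partial)(W_\lambda^1F)(0)=0$ for all $\lambda\in\Lambda$.
\end{theorem}

\subsection{Elliptic functions}
Let $\Lambda$ have density $D$, and let $\sigma$ be the Weierstrass sigma function of $\Lambda$ multiplied by $e^{-e_0z^2/2}$. It is odd, its zeros are simple and form the set $\Lambda$, and $\sigma'(0)=1$. Legendre's relation gives
\begin{equation}\label{eq:sigma}
W_\lambda^D\sigma=\chi(\lambda)\sigma,\qquad\lambda\in\Lambda,
\end{equation}
where $\chi=1$ on $2\Lambda$ and $\chi=-1$ elsewhere. In particular, $\sigma\in\calF_D^\infty$. Every entire function satisfying \eqref{eq:sigma} is a multiple of $\sigma$, because a nonconstant elliptic function has at least two poles. We write
$$
V=-(\log\sigma)''=\wp+e_0.
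$$
For $\Lambda=\Z+\tau\Z$ we have
\begin{equation}\label{eq:V}
V(z)=\sum_{m\in\Z}\frac{\pi^2}{\sin^2\pi(z+m\tau)}-\frac\pi{\Im\tau}.
\end{equation}

\subsection{Regular singular points}
We use the following facts about a linear differential equation at a regular singular point \cite{Ince}. Formal series solutions converge. Single-valued solutions are meromorphic. The order of a nonzero meromorphic solution is one of the exponents, that is, a root of the indicial polynomial.

\section{A differential equation for the frame property}\label{sec:ode}

Fix a lattice $\Lambda$ of density $D>1$. For a polynomial $P$, define
$$
T_P\Phi(z)=P(\partial_u)\big[\Phi(z+u)\,\sigma(z-\ell u)\big]_{u=0}.
$$
This is a differential operator of order $\deg P$, whose leading coefficient is a multiple of $\sigma$.

\begin{theorem}\label{thm:crit}
Let $0\ne g\in\operatorname{span}\{h_0,\dots,h_n\}$ and $P(X)=P_g(X/(\ell+1))$. Then $\calG(g,\Lambda)$ fails to be a frame if and only if $T_P\Phi=0$ has a nonzero solution $\Phi\in\calF^\infty_{\ell D}$.
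\end{theorem}

\begin{proof}
Put $s=(\ell+1)D$, and use on $\C^2$ the two coordinate systems related by
$$
z_1=z+\frac w{\ell+1},\qquad z_2=z-\frac{\ell w}{\ell+1}.
$$
Since $\ell D=\ell+1$, we have
\begin{equation}\label{eq:unitary}
\ell D|z_1|^2+D|z_2|^2=s|z|^2+|w|^2.
\end{equation}
Therefore $W^D_\lambda$, acting in $z_2$, is the product of $W^s_{\lambda/(\ell+1)}$ acting in $z$ and $W^1_{-\lambda}$ acting in $w$. Let $U_\lambda$ be $\chi(\lambda)$ times this operator. By \eqref{eq:weyl} and \eqref{eq:sigma}, the map $\lambda\mapsto U_\lambda$ is a representation of $\Lambda$. The entire functions that it fixes are exactly those of the form $\Psi=\Phi(z_1)\sigma(z_2)$. For such a function, $T_P\Phi(z)=P_g(\partial_w)\Psi(z,0)$.

Suppose that $T_P\Phi=0$ with $0\ne\Phi\in\calF_{\ell D}^\infty$. By \eqref{eq:unitary}, every $F_z=\Psi(z,\cdot)$ lies in $\calF_1^\infty$, and $P_g(\partial)F_z(0)=0$. Since $\Psi$ is fixed by all $U_\lambda$, the function $W_\lambda^1F_z$ is a multiple of $F_{z'}$ for some $z'$. Any nonzero $F_z$ thus satisfies the condition of Theorem \ref{thm:gro}.

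Conversely, let $F$ be as in Theorem \ref{thm:gro}. For $a\in\C$, set
$$
\Psi_a(z,w)=\sum_{\lambda\in\Lambda}\chi(\lambda)\,\big(W^s_{\lambda/(\ell+1)}W_a^s1\big)(z)\,\big(W^1_{-\lambda}F\big)(w).
$$
The weighted modulus of the factor depending on $z$ is a Gaussian centred at $a+\lambda/(\ell+1)$. So the series converges locally uniformly, and $|\Psi_a|\le Ce^{\pi(s|z|^2+|w|^2)/2}$. The sum is fixed by all $U_\lambda$. Hence $\Psi_a=\Phi_a(z_1)\sigma(z_2)$ with $\Phi_a\in\calF^\infty_{\ell D}$. Termwise differentiation gives $T_P\Phi_a=0$.

Finally,
$$
e^{-\pi s|a|^2/2}(W_b^sW_a^s1)(a)=e^{-\pi s|b|^2/2}e^{2\pi is\Im(\bar ba)}.
$$
Thus $a\mapsto e^{-\pi s|a|^2/2}\Psi_a(a,w)$ is an absolutely convergent Fourier series with constant term $F(w)$. It follows that $\Phi_a\ne0$ for some $a$.
\end{proof}

The substitution $\Phi=\sigma^\ell y$ gives an equation with elliptic coefficients. Indeed, Taylor expansion of $\log\sigma$ shows that $T_P(\sigma^\ell y)=\sigma^{\ell+1}L_Py$, where
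\begin{equation}\label{eq:L}
L_Py=P(\partial_u)\Big[y(z+u)\exp\Big(-\sum_{k\ge2}\big(\ell+(-\ell)^k\big)V^{(k-2)}(z)\frac{u^k}{k!}\Big)\Big]_{u=0}.
\end{equation}
For $P=X^n$ we write $T_n$ and $L_n$. The operator $L_n$ is monic and has no term of order $n-1$. It is homogeneous under dilations of $z$, and it commutes up to sign with $z\mapsto-z$. The first cases are
\begin{equation}\label{eq:L123}
L_1=\partial,\qquad L_2=\partial^2-\kappa V,\qquad L_3=\partial^3-3\kappa V\partial+\kappa(\ell-1)V'.
\end{equation}
The lattice points are regular singular points. For $n\geq1$,
\begin{equation}\label{eq:ind}
T_nz^m=m(m-1)\cdots(m-n+2)\,(m-n+1-n\ell)\,z^{m-n+1}+O(z^{m-n+2}).
\end{equation}
So, if $\deg P=n$, the exponents of $T_P$ are $0,1,\dots,n-2$ and $n-1+n\ell$. Those of $L_P$ are smaller by $\ell$. The exponents do not depend on the constant term of $V$.

Let $\calS$ be the space of entire solutions of $T_P\Phi=0$, and let $\calS_b=\calS\cap\calF^\infty_{\ell D}$. We abbreviate $W_\lambda=W_\lambda^{\ell D}$ and fix a basis $\lambda_1,\lambda_2$ of $\Lambda$.

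\begin{lemma}\label{lem:S}
Let $\deg P=n$.
\begin{enumerate}[(i)]
\item We have $\dim\calS\le n$, and $\calS,\calS_b$ are invariant under all $W_\lambda$. If all solutions near $0$ are holomorphic at $0$, then $\dim\calS=n$.
\item The dimension $d$ of any invariant subspace of $\calS$ satisfies $d\ell\in\Z$. The spectra of $W_{\lambda_1}$ and $W_{\lambda_2}$ on $\calS$ are invariant under multiplication by $e^{2\pi i\ell}$.
\item Let $\ell=p/r$ in lowest terms, and let $\dim\calS=r$. Let $Y$ be $\sigma^{-p}$ times the Wronskian of a basis of $\calS$. Then
$$
Y(z-\lambda)=\chi(\lambda)^p\det(W_\lambda|_\calS)\,Y(z).
$$
If $|Y|$ is $\Lambda$-periodic, then $\calS_b=\calS$.
\item Let $\ell\in\N$. Then $\calS_b\ne0$ if and only if $L_Py=0$ has a nonzero meromorphic solution with $y(z+\lambda_j)=\alpha_jy(z)$ and $|\alpha_1|=|\alpha_2|=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Translating both $z_1$ and $z_2$ by $\lambda$ amounts to translating $z$. Hence $T_PW_\lambda=\chi(\lambda)W_\lambda^{(\ell+1)D}T_P$. This gives the invariance. It also shows that the local behaviour of solutions is the same at all lattice points, so the last claim follows from the monodromy theorem.

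(ii) By \eqref{eq:weyl}, $W_{\lambda_1}W_{\lambda_2}=e^{\pm2\pi i\ell}W_{\lambda_2}W_{\lambda_1}$. Take determinants for the first claim. For the second, conjugate one operator by the other.

(iii) Applying $W_\lambda$ to each of $r$ functions applies $W_\lambda^{pD}$ to their Wronskian. With \eqref{eq:sigma} this gives the formula. By (ii), $W_{\lambda_j}$ has $r$ distinct eigenvalues of equal modulus. If $|Y|$ is periodic, this modulus is $1$. Then the $W_\lambda$ are uniformly bounded on $\calS$. Taking as norm the supremum over a fundamental domain, we obtain $\calS\subset\calF^\infty_{\ell D}$.

(iv) The $W_\lambda$ are commuting isometries of $\calS_b$. A joint eigenvector $\Phi$ gives the solution $y=\sigma^{-\ell}\Phi$. Conversely, the poles of $y$ have order at most $\ell$. So $\sigma^\ell y$ is entire, and its weighted modulus is periodic.
\end{proof}

Note that $Y$ in (iii) is the Wronskian of the corresponding solutions of $L_Py=0$. It is therefore constant if $r=n$ and $P$ has no term of degree $n-1$.

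\section{Proof of the main result}

The idea for part (3) is to treat $\tau$ and $\bar\tau$ as independent variables. We place the exceptional lattices in a complex analytic set, and we show that this set cannot contain a curve.

\subsection{Degenerating lattices}
Fix $n$ and $\ell$. Let $\HH$ and $\HH^-$ be the upper and lower half-planes, and let $\Omega=\HH\times\HH^-$. The group $\Gamma=\mathrm{SL}(2,\Z)$ acts diagonally on $\Omega$. It commutes with the antiholomorphic involution $\iota(\tau,\tau')=(\bar\tau',\bar\tau)$.

For $(\tau,\tau')\in\Omega$, put
$$
V_{\tau,\tau'}(z)=\sum_{m\in\Z}\frac{\pi^2}{\sin^2\pi(z+m\tau)}-\nu,\qquad \nu=\frac{2\pi i}{\tau-\tau'}.
$$
For $\tau'=\bar\tau$ this is \eqref{eq:V}. We write $t=\Im\tau$ and note that $|\nu|\le2\pi/t$. The transformation law of $E_2$ gives
\begin{equation}\label{eq:cov}
V_{\gamma\tau,\gamma\tau'}(z)=(c\tau+d)^2\,V_{\tau,\tau'}\big((c\tau+d)z\big),\qquad\gamma=\begin{psmallmatrix}a&b\\c&d\end{psmallmatrix}\in\Gamma.
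\end{equation}

Consider the equation $L_ny=0$ with $V=V_{\tau,\tau'}$. Let $A$ and $B$ be the matrices that transport Cauchy data along the segments from $\frac{1+\tau}2$ to $\frac{1+\tau}2+1$ and to $\frac{1+\tau}2+\tau$. They are holomorphic on $\Omega$.

The two segments generate the fundamental group of the punctured torus. Hence common eigenvectors of $A$ and $B$ correspond to \emph{Floquet solutions}, that is, nonzero meromorphic solutions with
$$
y(z+1)=\alpha y(z),\qquad y(z+\tau)=\beta y(z).
$$
The \emph{rate} of such a solution is the number $\xi\in\C$ with $\Re\xi=\log|\alpha|$ and $\Re(\xi\tau)=\log|\beta|$.

Let $\mathrm{He}_n(x)=\partial_u^ne^{xu-u^2/2}|_{u=0}$. The zeros of this polynomial are real, and they are nonzero if $n$ is even.

\begin{lemma}\label{lem:cusp}
The following hold with constants depending only on $n$ and $\ell$.
\begin{enumerate}[(i)]
\item For large $t$, every eigenvalue of $A$ has the form $e^{\xi_0}$, where $\xi_0=ix\sqrt{\kappa\nu}+O(e^{-\pi t/n})$ and $\mathrm{He}_n(x)=0$.
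\item If $\ell\in\N$ and $t$ is large, every rate satisfies $\xi=ix\sqrt{\kappa\nu}+O(1/t)$ for some zero $x$ of $\mathrm{He}_n$.
\item If $\ell\in\N$, every rate satisfies $|\xi|\le Ct^{-1/2}$, for all $(\tau,\tau')\in\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $d(z)=\operatorname{dist}(\Im z,t\Z)$. Where $d(z)\ge1$, the function $V+\nu$ and each of its derivatives are $O(e^{-2\pi d(z)})$.

(i) On the line $\Im z=t/2$, the coefficients of $L_n$ differ by $O(e^{-\pi t})$ from those of the constant coefficient operator with symbol $\zeta\mapsto\partial_u^ne^{\zeta u+\kappa\nu u^2/2}|_{u=0}$. The zeros of this symbol are the numbers $ix\sqrt{\kappa\nu}$. A perturbation of size $\varepsilon$ moves the eigenvalues of a bounded $n\times n$ matrix by $O(\varepsilon^{1/n})$, and the claim follows.

(ii) We first claim that there is $M$ such that $|y'(z)|<|y(z)|$ for every Floquet solution $y$, whenever $d(z)\ge M$. Otherwise we find parameters, solutions $y_j$ and points $z_j$ with $d(z_j)\to\infty$ and $|y_j'(z_j)|\ge|y_j(z_j)|$. Normalize the Cauchy data of $y_j$ at $z_j$ to have length one. A subsequence of $y_j(z_j+\cdot)$ then converges locally uniformly to a nonzero solution of $y^{(n)}=0$. The limit is $1$-periodic, since $\alpha_j\to1$ by (i). It is therefore a nonzero constant, which contradicts $|y'(0)|\ge|y(0)|$.

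Now write $\alpha=e^{\xi_0}$ as in (i). The function $y_0=e^{-\xi_0z}y$ is $1$-periodic. By Jensen's formula,
$$
m(s)=\int_0^1\log|y_0(x+is)|\,dx
$$
is continuous and piecewise linear. Its slope is $-2\pi$ times the winding number of $y_0$ along $is+[0,1]$. Where $d\ge M$ we have $|y_0'/y_0|\le2$, so the winding number is zero.

In a period parallelogram, $y$ has at most $\ell$ poles. It has equally many zeros, because $y'/y$ is elliptic. So the slope of $m$ never exceeds $2\pi\ell$ in modulus, and
$$
|\Re((\xi-\xi_0)\tau)|=|m(s+t)-m(s)|\le4\pi\ell M.
$$
Since $\xi-\xi_0$ is purely imaginary, this gives $|\xi-\xi_0|\le4\pi\ell M/t$.

(iii) By \eqref{eq:cov}, the action of $\gamma$ replaces $\xi$ by $(c\tau+d)\xi$, so it preserves $|\xi|^2t$. We may thus take $\tau$ in the standard fundamental domain. For large $t$ the bound follows from (ii). For bounded $t$ the pair $(\tau,\nu)$ stays in a compact set, so $A^{\pm1}$ and $B^{\pm1}$ are bounded.
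\end{proof}

\subsection{A Liouville-type lemma}
For $t_0\ge2$, put
$$
K=\{\tau:|\tau-it_0|\le\tfrac14\},\qquad U=K\times\{\tau'\in\HH^-:|\tau'|\le2\}.
$$

\begin{lemma}\label{lem:liouville}
Let $Z$ be a closed analytic subset of $\Omega$ that is invariant under $\Gamma$ and $\iota$ and disjoint from $U$. Then $Z$ is discrete.
\end{lemma}

\begin{proof}
The holomorphic function
$$
\psi(\tau,\tau')=\frac{\tau-\tau'}{(\tau+i)(\tau'-i)}
$$
satisfies $0<|\psi|\le1$ and $|\psi\circ\iota|=|\psi|$ on $\Omega$. Suppose that $Z$ has an irreducible component $Z'$ of positive dimension. Fix $P_0\in Z'$ and $0<\varepsilon<|\psi(P_0)|$.

\textbf{Step 1.} Let $\gamma\in\Gamma$ have columns $u_1,u_2$ with $\|u_1\|\ge\|u_2\|$. For $\tau\in K$ and $|\tau'|\ge2$,
$$
|\psi(\gamma\tau,\gamma\tau')|\le\frac{|\tau-\tau'|}{\|\tau u_1+u_2\|\,\|\tau'u_1+u_2\|}\le\frac{2|\tau-\tau'|}{\Im\tau\,|\tau'|\,\|u_1\|^2}\le\frac C{\|u_1\|^2}.
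$$
Let $E$ be the union of the discs $\gamma K$ over all such $\gamma$ with $C\|u_1\|^{-2}<\varepsilon$. These discs are locally finite, and any two are equal or disjoint. Since $Z$ misses every $\gamma U$ and is $\iota$-invariant,
\begin{equation}\label{eq:omit}
(\tau,\tau')\in Z,\quad|\psi(\tau,\tau')|\ge\varepsilon\quad\Longrightarrow\quad\tau\notin E\ \text{ and }\ \bar\tau'\notin E.
\end{equation}
The matrix $\gamma_0=\begin{psmallmatrix}0&-1\\1&0\end{psmallmatrix}$ fixes $i$. For all but finitely many $\gamma\in\Gamma$, one of $\gamma K$ and $\gamma\gamma_0K$ belongs to $E$. Hence there is $R$ such that every hyperbolic ball of radius $R$ centred in the orbit $\Gamma i$ contains a disc of $E$.

\textbf{Step 2.} Exhaust $\HH$ by an increasing sequence of relatively compact, smoothly bounded domains $G_j$ whose boundaries avoid $E$. Let $\omega_j$ be continuous on $\overline{G_j}$, harmonic on $G_j\setminus E$, equal to $0$ on $E\cap G_j$ and equal to $1$ on $\partial G_j$. The $\omega_j$ are subharmonic and decrease to a subharmonic function $\omega\ge0$ on $\HH$ that vanishes on $E$. We claim that $S=\sup\omega$ is zero.

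The upper semicontinuous regularization of $\sup_{\gamma\in\Gamma}\omega\circ\gamma$ is bounded, subharmonic and $\Gamma$-invariant. It descends to $\Gamma\backslash\HH\cong\C$, so it is constant, and its value is $S$.

On the other hand, let $\tau$ be within hyperbolic distance $1$ of $\Gamma i$. The ball of radius $R+1$ about $\tau$ contains a disc of $E$, and all these discs have the same hyperbolic area. The sub-mean value inequality gives $\omega(\tau)\le\theta S$, with $\theta<1$ independent of $\tau$. Hence $S\le\theta S$, and $S=0$.

\textbf{Step 3.} The set
$$
Z_j=\{(\tau,\tau')\in Z':|\psi|>\varepsilon,\ \tau\in G_j,\ \bar\tau'\in G_j\}
$$
is relatively compact in $Z'$, and it contains $P_0$ for large $j$. By \eqref{eq:omit}, the function
$$
\log\frac{|\psi|}\varepsilon-\big(\omega_j(\tau)+\omega_j(\bar\tau')\big)\log\frac1\varepsilon
$$
is pluriharmonic near every point of $Z_j$. It is continuous on $\overline{Z_j}$ and nonpositive on the boundary of $Z_j$ in $Z'$. As $Z'$ is connected and not compact, the maximum principle shows that it is nonpositive at $P_0$. Letting $j\to\infty$ gives $|\psi(P_0)|\le\varepsilon$, a contradiction.
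\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\textbf{Step 1: parts (1) and (2).} Suppose that $\calG(h_n,\Lambda)$ is not a frame. By Theorem \ref{thm:crit} and Lemma \ref{lem:S}, we have $d\ell\in\Z$ for some $1\le d\le n$. So $D$ is rational and $q-p\le n$. This proves (1).

Next let $n$ be odd and $\ell\in\N$. We consider elliptic functions with poles only on $\Lambda$. Since $T_n$ preserves entire functions, $L_n$ maps the even ones with pole order at most $\ell$ to odd ones with pole order at most $\ell+1$. These spaces have dimensions $\lfloor\ell/2\rfloor+1$ and $\lfloor\ell/2\rfloor$. So $L_n$ annihilates a nonzero elliptic function, and (2) follows from Lemma \ref{lem:S}(iv).

\textbf{Step 2: an analytic set.} We now assume that $\ell\notin\N$ or that $n$ is even. Let $\calN\subset\Omega$ consist of the points $(\tau,\bar\tau)$ such that the lattices of density $D$ similar to $\Z+\tau\Z$ do not give a frame. This set is invariant under $\Gamma$ and $\iota$. We must show that $\Gamma\backslash\calN$ is finite. By the homogeneity of $L_n$, we may rescale each lattice to $\Z+\tau\Z$.

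We claim that $t$ is bounded on $\calN$, and that $\calN$ lies in a closed analytic set $Z_0\subset\Omega$ that misses $U$ if $t_0$ is large.

Suppose first that $\ell\notin\N$. Let $Z_0$ be the zero set of
$$
\det(A\otimes I-e^{2\pi i\ell}I\otimes A).
$$
It consists of the points where two eigenvalues of $A$ have quotient $e^{2\pi i\ell}$. By \eqref{eq:sigma}, $A$ acts on $\sigma^{-\ell}\calS$ as a constant multiple of the operator $W_\lambda$ belonging to the period $-1$. So $\calN\subset Z_0$ by Lemma \ref{lem:S}(ii). By Lemma \ref{lem:cusp}(i), all eigenvalues of $A$ tend to $1$ as $t\to\infty$. Hence $t$ is bounded on $Z_0$, and the claim holds.

Suppose next that $\ell\in\N$ and $n$ is even. At a point of $\calN$ there is a Floquet solution of rate $0$, by Lemma \ref{lem:S}(iv). Since $\nu=\pi/t$ there, Lemma \ref{lem:cusp}(ii) gives $|x|\sqrt{\kappa\pi/t}=O(1/t)$ with $x\ne0$. So $t$ is bounded on $\calN$.

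Let $A^*=\overline{A\circ\iota}$ and $B^*=\overline{B\circ\iota}$, with entrywise conjugation. These are holomorphic on $\Omega$. Let $Z_0$ be the set of points at which there are nonzero $u,u^*\in\C^n$ with
$$
Au\otimes A^*u^*=u\otimes u^*,\qquad Bu\otimes B^*u^*=u\otimes u^*.
$$
It is the projection of an analytic subset of $\Omega\times\mathbb P^{n-1}\times\mathbb P^{n-1}$. By Remmert's proper mapping theorem, it is closed and analytic. It contains $\calN$, where we can take $u^*=\bar u$.

If $(\tau,\tau')\in Z_0$, there are Floquet solutions at $(\tau,\tau')$ and at $(\bar\tau',\bar\tau)$ with multipliers $(\alpha,\beta)$ and $(1/\bar\alpha,1/\bar\beta)$, respectively. Let $\xi$ and $\xi^*$ be their rates, and let $s=\Re\tau'$. Then
$$
\Re\big(\xi(\tau-s)\big)=\log|\beta|-s\log|\alpha|=-\Re\big(\xi^*(\bar\tau'-s)\big).
$$
Assume that $(\tau,\tau')\in U$. By Lemma \ref{lem:cusp}(iii), the right side has modulus at most $C|\Im\tau'|^{1/2}\le2C$. We also have $\tau-s=it_0+O(1)$ and $\nu=2\pi/t_0+O(t_0^{-2})$. By Lemma \ref{lem:cusp}(ii), the left side equals $-x\sqrt{2\pi\kappa t_0}+O(1)$, where $x\ne0$. This is impossible for large $t_0$, and the claim is proved.

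\textbf{Step 3: finiteness.} The set
$$
Z=\bigcap_{\gamma\in\Gamma}(\gamma Z_0\cap\iota\gamma Z_0)
$$
is closed and analytic, contains $\calN$, and satisfies the hypotheses of Lemma \ref{lem:liouville}. So it is discrete. The points of $\calN$ with $\tau$ in the standard fundamental domain lie in a compact subset of $\Omega$, because $t$ is bounded on $\calN$. Hence there are only finitely many of them.
\end{proof}

\section{The second and third Hermite functions}

\begin{proof}[Proof of Theorem \ref{thm:h2}]
Here $2\ell\in\N$, the equation is $y''=\kappa Vy$, and the exponents of $T_2$ are $0$ and $2\ell+1$. Put $H=\sum v_iJ_i^2$. Call an entire function $\Phi$ \emph{special} if it is even and $W_{2\lambda}\Phi=\Phi$ for all $\lambda\in\Lambda$. Special functions belong to $\calF^\infty_{\ell D}$.

\textbf{Step 1: $\calS$ contains a nonzero special function if and only if $\det H=0$.} By \eqref{eq:sigma}, the special functions are given by $\Phi(2w)=\sigma(w)^{4\ell}f(\wp(w))$, where $f$ is a polynomial of degree at most $2\ell$. Since $\sigma(2w)=-\wp'(w)\sigma(w)^4$, the function $y(2w)$ is then a multiple of $\wp'(w)^{-\ell}f(\wp(w))$.

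Put $x=\wp(w)$ and $Q(x)=\prod_{i=1}^3(x-e_i)$. We use $\wp(2w)=\frac14(\wp''/\wp')^2-2\wp$ and $\wp'''=12\wp\wp'$. The equation becomes
$$
\mathcal Mf:=Qf''-(\ell-\tfrac12)Q'f'+\ell(2\ell-1)xf=\kappa e_0f.
$$
Let $X=x-e_2$, so that $Q=X^3+3e_2X^2+\rho_2X$. For $k=-\ell,\dots,\ell$,
\begin{align*}
\mathcal MX^{\ell+k}={}&(k-\ell)(k+\tfrac12)X^{\ell+k+1}+e_2(3k^2-\kappa)X^{\ell+k}\\
&+\rho_2(k+\ell)(k-\tfrac12)X^{\ell+k-1}.
\end{align*}
Thus $\kappa e_0-\mathcal M$ is tridiagonal. Its diagonal entries are $\kappa v_2-3e_2k^2$. The two off-diagonal entries linking $k$ and $k+1$ have product
$$
-\rho_2(k+\tfrac12)^2(\ell-k)(\ell+k+1).
$$

Choose $\delta$ with $\delta^2=-\rho_2$. The symmetric matrix
$\begin{psmallmatrix}e_2&0&\delta\\0&e_2&0\\\delta&0&-2e_2\end{psmallmatrix}$
has the distinct eigenvalues $e_1,e_2,e_3$. So it is conjugate to $\operatorname{diag}(e_1,e_2,e_3)$ under $\mathrm{SO}(3,\C)$. This group acts on $(J_1,J_2,J_3)$ by conjugation in the spin representation, and $\sum J_i^2=\kappa$. Hence $H$ is similar to
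\begin{equation}\label{eq:jacobi}
\kappa v_2-3e_2J_3^2+\delta(J_1J_3+J_3J_1).
\end{equation}
This matrix is tridiagonal, with the same diagonal entries and the same off-diagonal products as $\kappa e_0-\mathcal M$. The two determinants therefore agree.

In view of Theorem \ref{thm:crit}, it remains for the equivalence to show that $\calS_b\ne0$ implies that $\calS$ contains a nonzero special function.

\textbf{Step 2: the case $q=p+2$.} Here $\ell=p/2$ with $p$ odd, so $\dim\calS=2$. The function $Y$ of Lemma \ref{lem:S}(iii) is constant, whence $\det(W_{\lambda_j}|_\calS)=-1$. The two eigenvalues of $W_{\lambda_j}$ are opposite, so they are $\pm1$. By \eqref{eq:weyl}, every $W_{2\lambda}$ is then the identity on $\calS$. The solution of order $2\ell+1$ at $0$ is unique up to scalars. It is even, because $2\ell+1$ is even, and so it is special.

\textbf{Step 3: the case $q=p+1$ and $\Lambda=a\Z+ib\Z$.} Lemma \ref{lem:S}(iv) gives a solution with $y(z+a)=\alpha y(z)$ and $y(z+ib)=\beta y(z)$, where $|\alpha|=|\beta|=1$. The function $\tilde y(z)=\overline{y(\bar z+ib)}$ solves the same equation, with multipliers $\bar\alpha$ and $\beta$.

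Near a lattice point, the solutions are spanned by $z^{-\ell}$ times an even series and $z^{\ell+1}$ times an even series. So $y\tilde y$ has no residues. As $y\tilde y$ has period $a$, the integral
$$
I(s)=\int_0^a(y\tilde y)(x+is)\,dx
$$
does not depend on $s\notin b\Z$. But $I(s+b)=\beta^2I(s)$, and $I(b/2)=\int_0^a|y(x+ib/2)|^2dx>0$. Hence $\beta^2=1$. In the same way, $\alpha^2=1$.

Thus $\Phi=\sigma^\ell y$ is fixed by all $W_{2\lambda}$. The odd part of $\Phi$ vanishes to order at least $2\ell+1$ at $0$. The corresponding solution of $L_2y=0$ has the same multipliers $\pm1$ as $y$. It is therefore entire, doubly periodic and zero at $0$, so it vanishes identically. Hence $\Phi$ is special.

\textbf{Step 4: counting.} For the lattice $\Z+it\Z$, the matrix $H$ is Hermitian. Label the half-periods so that $e_1=\wp(\frac12)$. Then \eqref{eq:V} gives
$$
H=\pi^2J_1^2-\kappa\pi/t+O(e^{-\pi t}),\qquad t\to\infty.
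$$
So for large $t$ the matrix $H$ is invertible. It has exactly one negative eigenvalue if $\ell\in\N$, and none otherwise.

Replacing $t$ by $1/t$ permutes the $v_i$ and multiplies them by $-t^2$. Hence the number of negative eigenvalues changes by $2\ell-1$, or by $2\ell+1$, as $t$ runs through $(0,\infty)$. The off-diagonal entries of \eqref{eq:jacobi} vanish only for $k=-\frac12$. So $\dim\ker H\le1$ in the first case, and $\dim\ker H\le2$ in the second. This gives at least $2\ell-1$, or $\ell+\frac12$, values of $t$ with $\det H=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:h3}]
Fix $i$ and let $X=\wp-e_i$. Then $V=X+v_i$ and $X'^2=4(X^3+3e_iX^2+\rho_iX)$. From \eqref{eq:L123} we compute
\begin{equation}\label{eq:L3}
L_3X^s=X'\big(a(s)X^s+b(s)X^{s-1}+c(s)X^{s-2}\big).
\end{equation}
The exponents of $T_3$ are $0$, $1$ and $2+3\ell$.

\textbf{Step 1: the case $q=p+3$.} By Lemma \ref{lem:S}, $\dim\calS$ is $0$ or $3$, and $\calS_b=\calS$. So the frame property fails if and only if all solutions $\Phi$ near $0$ are holomorphic.

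The exponents are $0,1,p+2$, and $T_3$ respects parity. Hence the series solutions of order $p+2$, and of the order in $\{0,1\}$ not congruent to $p$ modulo $2$, always exist. The only question is whether there is a series solution of order $m\in\{0,1\}$ with $m\equiv p\pmod 2$. We may take it to have the parity of $m$.

Since $1/X$ is a local coordinate for $z^2$, such a solution corresponds to a series
$$
y=\sum_{s\in s_0-\N_0}\gamma_sX^s,\qquad\gamma_{s_0}\ne0,\qquad s_0=\frac{\ell-m}2=-\ell+\Big\lfloor\frac p2\Big\rfloor.
$$
By \eqref{eq:L3}, the coefficients must satisfy
$$
a(s)\gamma_s+b(s+1)\gamma_{s+1}+c(s+2)\gamma_{s+2}=0.
$$
On $s_0-\N_0$, the polynomial $a$ vanishes only at $s_0$ and at $-\ell-1$. The equations for $s=s_0-1,\dots,-\ell-1$ say that $(\gamma_{-\ell},\dots,\gamma_{s_0})\in\ker M_i$. Every nonzero vector of this kernel has $\gamma_{s_0}\ne0$. The remaining equations can be solved recursively. So the frame property fails if and only if $\det M_i=0$, for any one $i$.

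\textbf{Step 2: the case $q=p+2$, reduction.} Now $2+3\ell\notin\Z$. By \eqref{eq:ind}, the solutions of $T_3\Phi=0$ that are holomorphic at $0$ form a plane. It is spanned by an even function $\Phi_0=1+\cdots$ and an odd function $\Phi_1=z+\cdots$.

By differentiation, the Wronskian of any two solutions of $L_3y=0$ is annihilated by
$$
L^\dagger=\partial^3-3\kappa V\partial-\kappa(\ell+2)V'.
$$
This is $L_3$ with $\ell$ replaced by $-1-\ell$, so its exponents are $-p$, $\ell+1$, $\ell+2$. It satisfies \eqref{eq:L3} with $a$ replaced by $a^\dagger(s)=-a(-s-1)$.

Let $\mathcal Y_i$ be the span of the meromorphic functions $X^{1/2},X^{3/2},\dots,X^\ell$. Since $a^\dagger(\ell)=c(\frac12)=0$, the restriction of $L^\dagger$ to $\mathcal Y_i$ is given by a square tridiagonal matrix. Moreover,
$$
b(-s)=-b(s),\qquad a^\dagger(s)c(s+1)=a(-s-1)c(-s).
$$
So the determinant of this matrix is $\pm\det M_i$. It remains to show that $\calS_b\ne0$ if and only if $L^\dagger$ has a nonzero solution in some $\mathcal Y_i$.

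\textbf{Step 3: the case $q=p+2$, conclusion.} Suppose that $\calS_b\ne0$. Then $\dim\calS=2$, so $\calS$ is spanned by $\Phi_0$ and $\Phi_1$. The function $Y$ of Lemma \ref{lem:S}(iii) is odd, has poles of order $p$ on $\Lambda$, and satisfies $L^\dagger Y=0$. Because $Y$ is odd, its multipliers are $\pm1$.

They are not all equal to $1$. Otherwise $\det(W_{\lambda_j}|_\calS)=-1$, and hence $W_{\lambda_j}=W_{\lambda_j}^{-1}=W_{-\lambda_j}$ on $\calS$. Then $W_{\lambda_1}$ and $W_{\lambda_2}$ would commute with $z\mapsto-z$ and preserve $\C\Phi_0$, contrary to Lemma \ref{lem:S}(ii).

So $Y$ has the multipliers of $X^{1/2}$ for some $i$, and $Y/X^{1/2}$ is an even elliptic function. It has no pole at the simple zero of $X^{1/2}$, since even elliptic functions have even order at half-periods. Thus it is a polynomial in $X$, and $Y\in\mathcal Y_i$.

Conversely, let $0\ne Y\in\mathcal Y_i$ satisfy $L^\dagger Y=0$. The Wronskian identifies the second exterior power of $\ker L_3$ with $\ker L^\dagger$, compatibly with analytic continuation. So $Y$ determines a plane $\mathcal P$ of solutions of $L_3y=0$.

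At any lattice point, the meromorphic solutions of $L^\dagger$ form a line, since only one exponent is an integer. This line contains $Y$. It also contains the Wronskian of the plane of those $y$ for which $\sigma^\ell y$ is holomorphic at that point. Hence every continuation of $\mathcal P$ to a lattice point coincides with the latter plane. It follows that $\sigma^\ell\mathcal P$ consists of entire functions, and $\dim\calS=2$. As $|Y|$ is periodic, Lemma \ref{lem:S}(iii) gives $\calS_b\ne0$.
\end{proof}

\section{Concluding remarks}

Theorem \ref{thm:crit} also gives the optimal result for linear combinations of Hermite functions. For rectangular lattices, the implication $(2)\Rightarrow(1)$ below is due to Lemvig \cite{Lem26}. Ulanovskii and Zlotnikov \cite{UZ} showed that (1) fails for rectangular lattices of density $n+1$.

\begin{corollary}
Let $n\in\N$, and let $\Lambda$ be a lattice of density $D>1$. The following are equivalent:
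\begin{enumerate}
\item $\calG(g,\Lambda)$ is a frame for every nonzero $g\in\operatorname{span}\{h_0,\dots,h_n\}$;
\item $D$ is irrational, or $D=\frac qp$ in lowest terms with $q\ge p+n+1$.
\end{enumerate}
\end{corollary}

\begin{proof}
The implication $(2)\Rightarrow(1)$ follows from Theorem \ref{thm:crit} and Lemma \ref{lem:S}(i),(ii). For the converse, let $r=q-p\le n$. If $r=1$, take $g=h_1$. For $r\ge2$, consider
$$
P=X^r+c_2X^{r-2}+\dots+c_r.
$$
By Lemma \ref{lem:S}(i),(iii), it suffices to choose $c=(c_2,\dots,c_r)$ so that $T_P\Phi=0$ has $r$ independent power series solutions at $0$.

\textbf{Step 1.} By \eqref{eq:ind}, $T_P$ maps $z^q\C[[z]]$ bijectively onto $z^{p+1}\C[[z]]$. So it is enough that the induced map
$$
\C[[z]]/(z^q)\to\C[[z]]/(z^{p+1})
$$
is not surjective. This map annihilates $z^{q-1}$. For $r-1\le m\le q-2$, it sends $z^m$ to an element of order exactly $m-r+1$, with leading coefficient independent of $c$. Let $\varphi$ be the functional on the target that annihilates these $p$ elements and satisfies $\varphi(z^p)=1$. We need a common zero of the $r-1$ polynomials
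$$
f_m(c)=\varphi(T_Pz^m),\qquad 0\le m\le r-2.
$$

\textbf{Step 2.} Give weight $k$ to $c_k$ and to the coefficient of $z^{k+1}$ in $\sigma$. Then $f_m$ is homogeneous of weight $q-1-m$. Its part of top weight in $c$ is therefore obtained by replacing $\sigma$ with $z$. In that case $T_P=zP(\partial)-\ell P'(\partial)$.

Suppose that these top parts all vanish at $c$. Write $\varphi(\Phi)=Q(\partial)\Phi(0)$ with a polynomial $Q\neq0$. Testing $\varphi\circ T_P=0$ on exponentials gives $Q'P=\ell QP'$. So $Q^r$ is a multiple of $P^p$. As $p$ and $r$ are coprime, $P$ is the $r$-th power of a linear polynomial, and thus $c=0$.

The top parts thus have only the trivial common zero. Consequently $(f_0,\dots,f_{r-2})$ is a proper polynomial map of $\C^{r-1}$ into itself, and hence it is surjective.
\end{proof}

We end with what is not settled here. First, for $h_2$ on non-rectangular lattices with $q=p+1$, the exact criterion is Lemma \ref{lem:S}(iv), and it does not reduce to the determinant of Theorem \ref{thm:h2}. For the hexagonal lattice of density $2$ we have $e_0=0$, and the determinant is $-e_1e_2e_3\ne0$. Yet $\Phi=W_a^2\sigma$ solves $T_2\Phi=0$ when $a$ is the centre of a lattice triangle, so the system is not a frame.

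Second, the proof of Theorem \ref{thm:main}(3) gives no bound for the number of exceptional lattices. For $n\ge4$ they are characterized by Theorem \ref{thm:crit}, but we do not have an explicit list.

\end{document}
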